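# Computing Approximate Equilibrium Payoffs in Stochastic Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Algorithms for stochastic games mostly deal with two opposed players, with discounted payoffs, or with memoryless strategies. Beyond these cases, it is undecidable whether a game has a Nash equilibrium whose payoff meets given bounds. This leaves open whether the problem becomes decidable once an arbitrarily small error is tolerated.

We show that it does, for concurrent stochastic games with limit-average payoffs, any number of players and unrestricted randomised strategies. In particular, the infimum of all $\varepsilon$ for which a game has an $\varepsilon$-equilibrium is computable to any precision. The algorithm needs exponential space in general, and polynomial space if the number of players is fixed and the inverse precision is given in unary.

## 1 Introduction

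Stochastic games model several agents who jointly control a finite-state system. In each round, the players choose actions, collect rewards and move the system to a random successor state. We consider the undiscounted case, where a player's payoff is the long-run average of her rewards. Turn-based games and games with terminal payoffs are special cases.

A basic question about such a game is the *constrained existence problem*: is there a Nash equilibrium whose payoff meets given bounds? Ummels and Wojtczak proved this problem undecidable, already for turn-based games with terminal payoffs [18, 19]. Bouyer, Markey and Stan obtained undecidability for concurrent games with three players [7]; see [9] for a recent account. These results concern exact equilibria, whereas the customary solution concept for undiscounted games is the $\varepsilon$-equilibrium. For instance, if the players share a communication channel, one may ask for a protocol that gives each of them throughput about $0.3$ and under which nobody gains more than $0.01$ by deviating.

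The known ways around undecidability restrict the game or the strategies. Values of zero-sum games can be approximated, by a recent result of Asadi and Chatterjee even in TFNP [4]. For *stationary* strategies in turn-based games, constrained existence is $\exists\mathbb R$-complete [11], and Asadi, Brice, Chatterjee and Thejaswini solve an approximate version in $\mathrm{FNP}^{\mathrm{NP}}$ [3]. Quitting games, which have only one non-terminal state, have been analysed through absorption paths [5]. Discounted games can be cut off after a computable number of rounds. That does not help here, since Sorin [16] exhibited a game whose discounted and finite-horizon equilibrium payoffs stay away from the undiscounted ones. Finally, Vieille's existence theorem for two players [20] does not say which payoffs are possible. We know of no earlier algorithm, of any complexity, for approximate constrained existence with unrestricted strategies.

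Our approach resembles the evaluation of quantile queries by Ummels and Baier [17]. They make the reward bound part of the state and write a linear program over pairs of a state and a remaining bound. An a priori estimate makes this program finite, where runs on which the bound stops changing need separate care. A search then yields the least feasible bound. Following them, we look for an a priori estimate, but our program has a vector of promised payoffs in place of the reward bound. This vector is real-valued, and it may move up and down for an unbounded time, so rounding it would accumulate errors. Our a priori estimate therefore concerns the *degree* of a polynomial solution of the program.

**Contributions.** First, we show that one can approximate the distance between any given polytope and the set of pairs (payoffs, bounds on the payoffs of deviations) that strategy profiles realise. For $k$ players and precision $\gamma$, the space required is polynomial in the input size and in $(k/\gamma)^k$. Second, we deduce that approximate constrained existence is decidable and that the least achievable regret is computable. Neither result presupposes that approximate equilibria exist.

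Several ingredients are borrowed. Promised payoffs go back to Abreu, Pearce and Stacchetti [1], and the duality between martingales and separating functions appears in Aumann and Hart [6]. Deviators are identified by an argument of Alon, Gunby, He, Shmaya and Solan [2]. Averaging a solution over shifts is a technique of Krylov [13], which we apply with Landau's polynomial kernel.

**Outline.** Section 2 fixes notation, and Sect. 3 defines equilibrium queries. Section 4 shows how promises can be enforced. The linear program, the degree bound and the algorithm are given in Sect. 5. Section 6 lists what remains open.

## 2 Preliminaries

Inequalities between vectors are read coordinatewise, and a scalar added to a vector is added to every coordinate. We write $\|\cdot\|$ for the maximum norm and $|\cdot|$ for the Euclidean norm. Distances refer to the maximum norm.

A *game* $\mathcal G$ has players $1,\dots,k$, a finite set $S$ of states, an initial state $s_0$, and a finite action set $A_i$ for each player. For each state $s$ and action profile $a$, it lists rational transition probabilities $\delta(s,a,t)$ and a rational reward vector $\mathit{rew}(s,a)\in[0,1]^k$.

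A *mix* $x=(x_1,\dots,x_k)$ consists of one distribution over actions per player, sampled independently. Playing $x$ in $s$ yields a random *outcome* $(a,t)$, and $\mathrm E_{s,x}$ denotes expectation over this outcome. We write $\mathrm E_{s,x}[\,\cdot\mid a_i]$ for the expectation when player $i$ plays $a_i$ and the others follow $x$. This is defined even if $x_i(a_i)=0$.

A *play* is a sequence $s_0a_0s_1a_1\dots$, and $h_n$ denotes its prefix ending in $s_n$. Such prefixes are called *histories*. A *profile* $\sigma$ assigns a mix to every history, so actions are observed and memory is unrestricted. The profile that remains after $h$, started in the last state of $h$, is denoted by $\sigma[h]$. The payoff of a play is the vector $f$ with
$$f_i=\liminf_{n\to\infty}\frac1n\sum_{l<n}\mathit{rew}_i(s_l,a_l).$$
Let $p(\sigma)$ be the expectation of $f$ under $\sigma$. Let $\beta_i(\sigma)$ be the supremum of the expected payoffs that player $i$ can obtain by changing only her own strategy. The *regret* of $\sigma$ is $\|\beta(\sigma)-p(\sigma)\|$, and $\sigma$ is an *$\varepsilon$-equilibrium* if its regret is at most $\varepsilon$. The *minmax value* $m_i(s)$ is the infimum of $\beta_i(\sigma)$ over all profiles started in $s$.

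We use Renegar's theorem that sentences over the ordered field of reals with a fixed number of quantifier alternations can be decided in polynomial space [15].

**Proposition 1.** *Given a rational $c$, one can decide in polynomial space whether $m_i(s)\le c$.*

*Proof.* For $0<\lambda<1$, let $y^\lambda\in\mathbb R^S$ be the unique solution of
$$y_s=\min_x\max_{a_i}\mathrm E_{s,x}[\lambda\,\mathit{rew}_i(s,a)+(1-\lambda)y_t\mid a_i]\qquad(s\in S).$$
Neyman [14] proved that $m_i(s)=\lim_{\lambda\to0}y^\lambda_s$. Hence $m_i(s)\le c$ is expressed by a sentence of polynomial size with a fixed number of alternations. ∎

## 3 Equilibrium queries

The behaviour of all profiles is summarised by the set
$$D=\{(p(\sigma),u):\ \sigma\text{ a profile started in }s_0,\ \beta(\sigma)\le u\le1\}\subseteq[0,1]^{2k}.$$
An *equilibrium query* is a nonempty polytope $Q\subseteq[0,1]^{2k}$, given by rational inequalities. Its *value* is
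$$\mathrm{val}(Q)=\inf\{\|z-z'\|:z\in D,\ z'\in Q\}.$$
For a nonempty polytope $P\subseteq[0,1]^k$ and $\varepsilon\ge0$, let
$$Q(P,\varepsilon)=\{(v,u)\in[0,1]^{2k}:v\in P,\ u\le v+\varepsilon\}.$$

**Proposition 2.**

1. *If some $\varepsilon$-equilibrium has its payoff in $P$, then $\mathrm{val}(Q(P,\varepsilon))=0$.*
2. *If $\mathrm{val}(Q(P,\varepsilon))<\gamma$, then some $(\varepsilon+2\gamma)$-equilibrium has its payoff within $\gamma$ of $P$.*
3. *The infimum of the regrets of all profiles is $2\,\mathrm{val}(Q([0,1]^k,0))$.*

*Proof.* Claims 1 and 2 are immediate from the definitions. For 3, note that a point $(v,u)\in D$ satisfies $u\ge v$, so its distance from $Q([0,1]^k,0)$ is $\|u-v\|/2$. ∎

## 4 Enforcing promises

From now on, fix $\eta\le1/100$ such that $1/\eta$ is an integer, and let $\Gamma=\{0,\eta,2\eta,\dots,1\}^k$. Let $\tilde m_i(s)$ be $m_i(s)$ rounded up to a multiple of $\eta$, which is computable by Proposition 1. The *threat* of a mix $x$ in state $s$ is the vector $\theta(s,x)\in[0,1]^k$ with
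$$\theta_i(s,x)=\max_{a_i}\mathrm E_{s,x}[\tilde m_i(t)\mid a_i].$$
It bounds what a player can get by deviating once if she is punished afterwards. When a profile $\sigma$ is understood and $h$ ends in $s$, we write $\theta(h)$ for $\theta(s,\sigma(h))$. We have
$$m(s)\le\theta(h)\le\beta(\sigma[h])+\eta. \tag{1}$$
The first inequality holds because the opponents of a player can play $\sigma(h)$ and then punish her. The second holds because she can play any action and then secure nearly her minmax value.

### 4.1 Bounded threats

We first describe the payoffs that are possible while the threat stays below a fixed vector. The next lemma is an end-component analysis in the style of [8, 10], and its proof is deferred to the appendix.

**Lemma 3.** *There are sets $Z_r(s)\subseteq[0,1]^k$, for $r\in\Gamma$ and $s\in S$, with the following properties.*

1. *For every $w\in Z_r(s)$ there is a profile started in $s$ under which, almost surely, $f=w$ and all mixes played have threat at most $r$.*
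2. *Under any profile, almost every play satisfies the following: if $\min(\theta(h_n)+\eta,1)\le r$ for all large $n$, then $f\in Z_r(s_n)$ for all large $n$.*
3. *Whether a given $w\in\Gamma$ lies within $\eta$ of $Z_r(s)$ can be decided in polynomial space.*

### 4.2 Promises that are rarely broken

A deviator may steer the play towards histories that are otherwise very unlikely. The following lemma, adapted together with its proof from [2], says that she can then be identified.

**Lemma 4.** *Let $H$ be a prefix-free set of histories that is reached with probability at most $q$ under $\sigma$. One can blame a player at each $h\in H$ in such a way that, whenever a single player deviates from $\sigma$, somebody else is blamed with probability at most $2k^2\sqrt q$.*

*Proof.* First fix one deviation for each player. Let $\mu(h)$, $\mu_i(h)$ and $\mu_{ij}(h)$ be the probabilities of $h$ when nobody deviates, when $i$ deviates, and when both $i$ and $j$ deviate. Each is a product with one factor per player and one for the transitions, so $\mu_i\mu_j=\mu\mu_{ij}$ for $i\ne j$. At $h$, blame a player $j$ who maximises $\mu_j(h)$. For $i\neq j$, Cauchy–Schwarz gives
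$$\sum_{h\text{ blames }j}\mu_i(h)\le\sum_{h\in H}\sqrt{\mu(h)\mu_{ij}(h)}\le\sqrt q.$$
Hence the $k$ error probabilities sum to at most $k^2\sqrt q$.

Now allow randomised rules $\rho$, which assign a distribution over players to each $h\in H$. They form a compact convex set in the product topology. The tuples $(\mu_1,\dots,\mu_k)$ form a convex set, by Kuhn's theorem. The total error $\sum_i\sum_h\mu_i(h)(1-\rho_i(h))$ is affine in both arguments and continuous in $\rho$. Under these conditions, Kneser's minimax theorem [12] allows us to exchange minimum and supremum. So a single rule $\rho$ has total error at most $k^2\sqrt q$ against all deviations.

Finally, blame a player who maximises $\rho_i(h)$. A player who is not blamed has $\rho_i(h)\le1/2$, so the error at most doubles. ∎

A *promise* for $\sigma$ is a map $u$ from histories to $\mathbb R^k$ that stops changing after some fixed number of rounds and satisfies
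$$u_i(h)=\mathrm E_{s,\sigma(h)}[u_i(hat)\mid a_i]$$
for all $i$, all $a_i$ and all histories $h$, where $s$ is the last state of $h$. A history is *bad* if $u_i(h)<\theta_i(h)$ for some $i$. A play *keeps* the promise if it has no bad prefix and $f$ is at most the final value of $u$.

**Lemma 5.** *Let $u$ be a promise for $\sigma$, let $0<\zeta<1/2$, and let $\tau$ be the first time at which the history is bad. Assume that, under $\sigma$, the promise is kept with probability at least $1-\zeta$, and that*
$$\mathrm E[(1-u_i(h_\tau))_+;\ \tau<\infty]\le\zeta\quad\text{for all }i.$$
*Then there is a profile $\sigma'$ with $\|p(\sigma')-p(\sigma)\|\le6k^3\zeta^{1/4}$ and $\beta(\sigma')\le u(s_0)+6k^3\zeta^{1/4}$.*

*Proof.* By inner regularity, there is a closed set $C$ of plays that keep the promise, with probability at least $1-2\zeta$. Put $e_i(h)=(1-u_i(h))_+$ if $h$ is bad, and $e_i(h)=0$ otherwise. Along a play, define
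$$\Lambda_i(h_n)=\sum_{l<n}\mathrm E_{s_l,\sigma(h_l)}[e_i(h_lat)\mid a_{l,i}],$$
where $a_{l,i}$ is the action that player $i$ took in round $l$.

Raise an *alarm* at the first history that has no extension in $C$ or satisfies $\Lambda_i>\sqrt\zeta$ for some $i$. Note that bad histories have no extension in $C$. Under $\sigma$, the sum $\Lambda_i$, stopped at the alarm, therefore has expectation at most $\mathrm E[e_i(h_\tau);\tau<\infty]\le\zeta$. By Markov's inequality, the alarm has probability at most $2\zeta+k\sqrt\zeta\le3k\sqrt\zeta$.

The profile $\sigma'$ follows $\sigma$ until the alarm. If the alarm occurs in state $s$, a player $j$ is blamed according to Lemma 4, and the players switch to a profile with $\beta_j\le m_j(s)+\sqrt\zeta$. The bound on $p(\sigma')$ follows from the bound on the probability of the alarm.

Now let player $i$ deviate. For a history $h$ ending in $s$, define
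$$\Phi(h)=\begin{cases}u_i(h)+e_i(h)+\sqrt\zeta-\Lambda_i(h)&\text{if }\Lambda_i(h)\le\sqrt\zeta,\\ m_i(s)&\text{otherwise.}\end{cases}$$
Before the alarm, $h$ is not bad and $\Phi(h)\ge u_i(h)\ge\theta_i(h)$. The action $a_i$ chosen at $h$ determines the next value of $\Lambda_i$. If this value is at most $\sqrt\zeta$, then the expected next value of $\Phi$ equals $\Phi(h)$. Otherwise it equals $\mathrm E_{s,\sigma(h)}[m_i(t)\mid a_i]\le\theta_i(h)\le\Phi(h)$. Hence $\Phi$, stopped at the alarm, is a bounded supermartingale that starts at $u_i(s_0)+\sqrt\zeta$.

At an alarm in state $s$ we have $\Phi\ge m_i(s)$. Indeed, in the first case of the definition, $u_i+e_i\ge1$ if the history is bad, and (1) applies if it is not. If there is never an alarm, then the play lies in the closed set $C$, so $\lim\Phi\ge f_i$. Adding the slack of the punishment and the probability that somebody else is blamed, we see that the deviation yields at most
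$$u_i(s_0)+2\sqrt\zeta+2k^2(3k\sqrt\zeta)^{1/2}\le u_i(s_0)+6k^3\zeta^{1/4}.\qquad∎$$

## 5 Evaluating equilibrium queries

Fix a query $Q$ and a number $c\in[0,1]$. Let $Q_c$ be the set of points of $[0,1]^{2k}$ within distance $c$ of $Q$. We use the parameters
$$\xi=\eta/k,\qquad\kappa=\xi^{100},\qquad\alpha=6k\kappa/\eta^2,\qquad R=1+1/\kappa,$$
and the box $B=[0,R]^{2k}$.

### 5.1 A linear program

We extend a state $s$ by a bound $r\in\Gamma$ on the threat and by a point $z=(v,u)\in\mathbb R^{2k}$. Here $v$ stands for the expected payoff and $u$ for the promise. Define
$$\mathit{Safe}_r=\{(v,u)\in B:u\ge r-5\eta\}.$$
Let $\mathit{Goal}_{s,r}$ consist of those $(v,u)\in\mathit{Safe}_r$ for which some $w\in\Gamma$ within $\eta$ of $Z_r(s)$ satisfies $\|v-w\|\le\eta$ and $u\ge w-\eta$.

A *step* from $(s,r)$ consists of a mix $x$ with $\theta(s,x)\le r$ and, for each outcome $(a,t)$, a new bound $r'\in\Gamma$ and an increment $d=(d^v,d^u)\in\mathbb R^{2k}$. We require
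$$\mathrm E_{s,x}[d^v]=0\qquad\text{and}\qquad\mathrm E_{s,x}[d^u_i\mid a_i]=0\quad\text{for all }i,a_i.$$
The step leads from $(s,r,z)$ to $(t,r',z+d)$. An outcome with $r'\ne r$ is a *switch*, and $[r'\ne r]$ denotes its indicator. The set of steps does not depend on $z$, which will be essential.

The program $\mathrm{LP}_c$ has one unknown $F_{s,r}(z)$ for all $s\in S$, $r\in\Gamma$ and $z\in B$. Its constraints are as follows.

- **(L1)** $F_{s,r}(z)\ge0$.
- **(L2)** $F_{s,r}(z)\ge1-\kappa$ for $z\in\mathit{Goal}_{s,r}$.
- **(L3)** For $z\in\mathit{Safe}_r$ and every step from $(s,r)$ with $z+d\in B$ for all outcomes,
$$F_{s,r}(z)\ge\mathrm E_{s,x}\big[F_{t,r'}(z+d)-\kappa|d|^2-2\kappa[r'\ne r]\big].$$
- **(L4)** $F_{s_0,r}(z)<1-\alpha$ for all $r\in\Gamma$ and $z\in Q_c$.

**Lemma 6.** *If $\mathrm{LP}_c$ has a solution, then $\mathrm{val}(Q)\ge c$.*

*Proof.* It suffices to show that $D\cap Q_c$ is empty. Assume that it contains $z_0=(p(\sigma),u_0)$, where $u_0\ge\beta(\sigma)$. We turn $\sigma$ into a sequence of steps.

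Let $v(h)=p(\sigma[h])$ and $b(h)=\beta(\sigma[h])$. For $h$ ending in $s$, let
$$\bar b_i(h,a_i)=\mathrm E_{s,\sigma(h)}[b_i(hat)\mid a_i].$$
Then $\bar b_i(h,a_i)\le b_i(h)$, since player $i$ can play $a_i$ and continue almost optimally. Define $u(s_0)=u_0$ and
$$u_i(hat)=u_i(h)+b_i(hat)-\bar b_i(h,a_i).$$
By induction, $u\ge b\ge v\ge0$. The increments of $z=(v,u)$ have the conditional means required of a step, and their coordinates lie in $[-1,1]$. In particular, $z$ is a martingale under $\sigma$.

For each coordinate of $z$, the expected sum of squared increments is at most $1$. For $v_i$ this holds because $v_i$ is a martingale in $[0,1]$. For $u_i$, the expected squared increment given $h$ and $a_i$ is
$$\mathrm E[(1-b_i(hat))^2\mid a_i]-(1-\bar b_i(h,a_i))^2\ \le\ \mathrm E[(1-b_i(hat))^2\mid a_i]-(1-b_i(h))^2,$$
and these bounds telescope.

We *reset* $r$ at time $0$ and whenever $u$ has moved by at least $\eta$ since the last reset. A reset sets $r_i=\min(1,\eta\lceil u_i/\eta\rceil+3\eta)$. By (1), at all times
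$$u\ge r-5\eta\qquad\text{and}\qquad\min(\theta(h)+\eta,1)\le r.$$
So each round of $\sigma$ is a step. By orthogonality of martingale increments, the expected number of resets after time $0$ is at most $k/\eta^2$.

Stop as soon as $z\in\mathit{Goal}_{s,r}$ or some $u_i$ exceeds $1/\kappa$. Until then, (L3) applies to every round. By the maximal inequality for nonnegative martingales, some $u_i$ ever exceeds $1/\kappa$ with probability at most $k\kappa$.

On almost every other play, $r$ is eventually constant, and Lemma 3 gives $f\in Z_r(s_n)$ for large $n$. Moreover, $v(h_n)\to f$ by Lévy's zero-one law. Choosing $w\in\Gamma$ within $\eta/2$ of $f$ and recalling that $u\ge v$, we see that the play reaches $\mathit{Goal}$.

Iterating (L3) for $n$ rounds, applying (L1) and (L2), and letting $n\to\infty$, we obtain for the initial $r$ that
$$F_{s_0,r}(z_0)\ge(1-\kappa)(1-k\kappa)-2k\kappa-2k\kappa/\eta^2\ge1-\alpha.$$
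This contradicts (L4). ∎

### 5.2 A bound on the degree

For the converse, we relax the conditions slightly. For $X\subseteq\mathbb R^{2k}$, let $X^+$ be the open set of points at distance less than $\eta$ from $X$.

A *plan* from $(s,r,z)$, where $z\in\mathbb R^{2k}$, is a finite tree. It either stops, or it takes a step and continues with a plan for each outcome. A step that contains a switch is permitted only if $z\in\mathit{Safe}_r^+$. A run of the plan *wins* if it stops in some $(s,r,z)$ with $z\in\mathit{Goal}_{s,r}^+$, and it *loses* otherwise. The *gain* of the plan is
$$\Pr(\text{win})-\kappa\,\mathrm E\Big[\sum|d|^2+\text{number of switches}\Big].$$

Let $W_{s,r}(z)\in[0,1]$ be the supremum of the gains of all plans from $(s,r,z)$. A fixed tree of steps is permitted for an open set of starting points $z$, on which its gain is lower semicontinuous. Hence $W_{s,r}$ is lower semicontinuous, and in particular measurable.

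**Lemma 7.** *If $W_{s_0,r}(z_0)>1-2\alpha$ for some $r\in\Gamma$ and $z_0\in Q_c^+$, then $\mathrm{val}(Q)\le c+9\eta$.*

*Proof.* Take a plan with gain greater than $1-2\alpha$. Let $z_n=(v_n,u_n)$ be the point after $n$ steps, kept constant once the plan stops, and let $z_\infty$ be its final value. This is a martingale, and the bound on the gain gives
$$\Pr(\text{lose})\le2\alpha\le\xi^{97},\qquad \mathrm E|z_\infty-z_0|^2\le2\alpha/\kappa\le\xi^{-3}.$$
By Cauchy–Schwarz, any two stopping times $n\le n'$ and any event $Y$ satisfy
$$\mathrm E\big[\,|z_{n'}-z_n|;\ Y\big]\le\big(\xi^{-3}\Pr(Y)\big)^{1/2}. \tag{2}$$
For the event of losing, the right-hand side is at most $\xi^{47}$.

Let $\sigma$ play the mixes of the plan. If a run wins in $(s,r,z_\infty)$, then some $w\in Z_r(s)$ satisfies $\|v_\infty-w\|\le3\eta$ and $u_\infty\ge w-3\eta$. In that case, $\sigma$ continues with the profile that Lemma 3 provides for $w$. After a losing run, it continues arbitrarily. Since $\mathrm E[v_\infty]=v_0$ and $\|f-v_0\|\le2$, inequality (2) yields
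$$\|p(\sigma)-v_0\|\le3\eta+2\xi^{97}+\xi^{47}\le4\eta.$$

The map $\bar u=u+7\eta$ is a promise for $\sigma$. After a win, almost surely all threats are at most $r\le u_\infty+6\eta$, and $f\le u_\infty+3\eta$. So, up to a null set, a winning run can fail to keep the promise only if $u_i<r_i-7\eta$ holds for some $i$ at some time during the plan.

Fix $i$, and let $Y$ be the event that this happens. On $Y$, let $n$ be the first such time and $r$ the bound at that time. Let $n'$ be the first time from $n$ on at which $u_i>r_i-6\eta$ or the plan stops. A run can neither switch nor win before it visits $\mathit{Safe}_r^+$. Hence, on winning runs, $u_i$ rises by at least $\eta$ between $n$ and $n'$. Optional stopping and (2) give
$$0=\mathrm E[u_{n',i}-u_{n,i};\ Y]\ge\eta\Pr(Y\cap\text{win})-\xi^{47}.$$
Summing over $i$, the promise is broken with probability at most $\xi^{97}+k\xi^{47}/\eta\le\xi^{45}$.

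Since $\bar u(s_0)\ge0$, we have $(1-\bar u_i(h_\tau))_+\le1+|z_\tau-z_0|$ at the first bad time $\tau$. By (2),
$$\mathrm E[(1-\bar u_i(h_\tau))_+;\ \tau<\infty]\le\xi^{45}+\xi^{21}.$$
Thus Lemma 5 applies with $\zeta=\xi^{16}$, and $6k^3\zeta^{1/4}\le\eta$. We obtain a profile $\sigma'$ with $\|p(\sigma')-v_0\|\le5\eta$ and $\beta(\sigma')\le u_0+8\eta$.

Choose $(v^*,u^*)\in Q_c$ within $\eta$ of $z_0$. Then $(p(\sigma'),\min(u^*+9\eta,1))$ belongs to $D$ and lies within $9\eta$ of $(v^*,u^*)$. ∎

The next lemma is the a priori bound that makes the program finite. Approximating $W$ by a polynomial would not suffice, because (L3) has no slack for steps that neither switch nor move $z$. We use an average of shifts of $W$, which preserves these inequalities exactly. Let
$$\Delta=4kR^2/(\kappa\eta^2)=(k/\eta)^{O(1)}.$$

**Lemma 8.** *If $\mathrm{val}(Q)>c+9\eta$, then $\mathrm{LP}_c$ has a solution in which every $F_{s,r}$ is a polynomial of degree at most $2\Delta$ in each variable.*

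*Proof.* We first claim that $W_{s,r}$ vanishes outside $[-R,2R]^{2k}$. From such a point $z$, a winning run ends at distance at least $1/\kappa$ from $z$. Every plan therefore satisfies
$$\kappa\,\mathrm E\sum|d|^2=\kappa\,\mathrm E|z_\infty-z|^2\ge\Pr(\text{win}),$$
which proves the claim.

Next, fix a step from $(s,r)$. Following it by almost optimal plans shows that
$$W_{s,r}(z)\ge\mathrm E_{s,x}\big[W_{t,r'}(z+d)-\kappa|d|^2-\kappa[r'\ne r]\big]\qquad(z\in\mathit{Safe}_r^+). \tag{3}$$
If we replace every $r'$ by $r$, the step is permitted everywhere. Since $0\le W\le1$, this gives
$$W_{s,r}(z)\ge\mathrm E_{s,x}\big[W_{t,r'}(z+d)-\kappa|d|^2-[r'\ne r]\big]\qquad(z\in\mathbb R^{2k}). \tag{4}$$

Let $\Omega=[-2R,2R]^{2k}$, and let $K$ be the multiple of the polynomial
$$\prod_{j=1}^{2k}\Big(1-\frac{y_j^2}{4R^2}\Big)^{\Delta}$$
that is a probability density on $\Omega$. Under this density, each coordinate has mean $0$ and variance $4R^2/(2\Delta+3)$. By Chebyshev's inequality, the set $\{y:\|y\|\ge\eta\}$ has mass at most $\kappa$. For $z\in B$, define
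$$F_{s,r}(z)=\int_\Omega W_{s,r}(z+y)K(y)\,dy=\int_{[-R,2R]^{2k}}W_{s,r}(y)K(y-z)\,dy.$$
The two integrals agree by the claim, because $z+\Omega\supseteq[-R,2R]^{2k}$. The second one is a polynomial in $z$ of the required degree.

It remains to check the constraints. Constraint (L1) is clear. If $z\in\mathit{Goal}_{s,r}$, then $W_{s,r}(z+y)=1$ for $\|y\|<\eta$, which proves (L2).

For (L3), let $z\in\mathit{Safe}_r$. Apply (3) at $z+y$ if $\|y\|<\eta$, apply (4) otherwise, and integrate against $K$. The coefficient of $[r'\ne r]$ that is subtracted is at most $\kappa+\kappa$, as required.

Finally, let $z\in Q_c$. By Lemma 7, $W_{s_0,r}(z+y)\le1-2\alpha$ for $\|y\|<\eta$. Hence $F_{s_0,r}(z)\le1-2\alpha+\kappa<1-\alpha$, which is (L4). ∎

### 5.3 The algorithm

**Theorem 9.** *Given a game $\mathcal G$ with $k$ players, a query $Q$ and a rational $\gamma\in(0,1)$, one can compute $\mathrm{val}(Q)$ up to an additive error of $\gamma$ in space polynomial in the sizes of $\mathcal G$, $Q$ and $\gamma$ and in $(k/\gamma)^k$.*

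*Proof.* Let $1/\eta=\max(100,\lceil9/\gamma\rceil)$. We may assume $\gamma\le1/2$. Using Proposition 1 and Lemma 3, compute $\tilde m$ and, for all $s$ and $r$, the points of $\Gamma$ within $\eta$ of $Z_r(s)$. For each $c\in\{0,\eta,\dots,1\}$, decide whether $\mathrm{LP}_c$ has a solution of the form given in Lemma 8. Output the least $c$ for which it has none.

Such a $c$ exists, because $Q_1$ contains $D$ and the proof of Lemma 6 then excludes a solution. By Lemma 8, $\mathrm{val}(Q)\le c+9\eta$. If $c>0$, Lemma 6 applied to $c-\eta$ gives $\mathrm{val}(Q)\ge c-\eta$. So the output is correct.

Each test is an $\exists\forall$ sentence over the reals. The existential variables are the $|S|\cdot|\Gamma|\cdot(2\Delta+1)^{2k}=|S|\cdot(k/\gamma)^{O(k)}$ coefficients of the polynomials. The universal variables are $z$, a point of $Q$ witnessing $z\in Q_c$, the mix $x$, and the increments $d$. To avoid listing all combinations of new bounds in (L3), we use one more universal variable $y$ per outcome $(a,t)$, subject to
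$$\bigvee_{r'\in\Gamma}y=F_{t,r'}(z+d)-2\kappa[r'\ne r].$$
The sentence has size polynomial in the input size and in $(k/\gamma)^k$, so Renegar's theorem gives the bound. ∎

Together with Proposition 2, the theorem has the following consequences.

**Corollary 10.** *There is an algorithm that, given a game, a rational polytope $P$ and rationals $\varepsilon\ge0$ and $\gamma\in(0,1)$,*

- *accepts if some $\varepsilon$-equilibrium has its payoff in $P$, and*
- *rejects if no $(\varepsilon+\gamma)$-equilibrium has its payoff within $\gamma$ of $P$.*

*Moreover, the infimum of all $\varepsilon$ for which the game has an $\varepsilon$-equilibrium can be computed up to $\gamma$. Both tasks need exponential space, and polynomial space if $k$ is fixed and $1/\gamma$ is given in unary.*

*Proof.* Compute $\mathrm{val}(Q(P,\varepsilon))$ up to $\gamma/5$, and accept if the result is at most $\gamma/5$. If the value is $0$, the algorithm accepts. If it accepts, the value is less than $\gamma/2$. Now apply claims 1 and 2 of Proposition 2. The second statement follows from claim 3. ∎

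The tolerance cannot be removed: for $\varepsilon=\gamma=0$, the problem is the undecidable one of [18, 19].

## 6 Conclusions

Constrained existence of equilibria in undiscounted stochastic games becomes decidable as soon as any positive error is allowed. The algorithm searches over a family of linear programs in which the bounds of interest are part of the state. What makes the search effective is the degree bound of Lemma 8, which relies only on the fact that the available steps are invariant under shifts of the promise.

Several questions remain. We have not determined the exact complexity, and we made no attempt to optimise the exponents. The algorithm establishes that an approximate equilibrium exists but does not output one, since Lemmas 4 and 5 are not constructive as stated. It also does not decide whether a value is exactly $0$. Finally, Lemma 4 requires that actions are observed, and we do not know what happens if the players see only the states.

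## A Proof of Lemma 3

Let $L=\eta^{-1}\sum_i|A_i|$. A *grid mix* is a mix whose probabilities are multiples of $1/L$. Consider the finite Markov decision process on $S$ whose actions are the grid mixes, with the induced transition probabilities $\delta(s,y,t)$ and expected rewards.

An *end component* is a nonempty set $E$ of pairs $(s,y)$ whose states are closed under, and strongly connected by, the transitions of these pairs. A *flow* is a distribution $\phi$ on $E$ with
$$\sum_y\phi(t,y)=\sum_{(s,y)}\phi(s,y)\,\delta(s,y,t)\qquad\text{for all }t.$$
We write $\mathit{rew}(\phi)$ for its mean reward.

Put $w$ into $Z_r(s)$ if there is an end component that contains the state $s$, has only pairs of threat at most $r$, and has flows $\phi^1,\dots,\phi^k$ with $w_i=\min_j\mathit{rew}_i(\phi^j)$ for all $i$.

The strong law of large numbers for bounded martingale differences has two consequences under any scheduler. Almost surely, every limit point of the empirical distributions of pairs satisfies the flow equations. Also almost surely, the average reward differs from the mean reward of the empirical distribution by $o(1)$.

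*Claim 1.* The flows of $E$ form a rational polytope. It contains a point of full support, namely the stationary distribution under uniform choices. Hence the rational flows of full support are dense in it.

Given such a flow $\phi$, let the players go through the mixes at each state $s$ in a fixed cyclic order, with frequencies proportional to $\phi(s,\cdot)$. This needs no shared randomness. These proportions define an irreducible chain, so $\phi$ is the only flow that has them. Thus the average reward tends to $\mathit{rew}(\phi)$ almost surely, from every state of $E$.

Choose such flows $\phi_n$ with $\|\mathit{rew}(\phi_n)-\mathit{rew}(\phi^j)\|\le1/n$ for $j\equiv n\pmod k$. Choose $N_n$ such that, from every state of $E$, with probability at least $1-2^{-n}$, all averages over at least $N_n$ rounds of the $n$th rule are within $1/n$ of $\mathit{rew}(\phi_n)$. Play these rules in succession, the $n$th for
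$$T_n\ge n\,(N_n+N_{n+1}+T_1+\dots+T_{n-1})$$
rounds. By the Borel–Cantelli lemma, almost surely the running average approaches the convex hull of the vectors $\mathit{rew}(\phi^j)$ and has each of them as a limit point. Hence $f=w$.

*Claim 2.* Every distribution over $A_i$ is a convex combination of grid distributions that differ from it by at most $1/L$ in each entry. Let each player, independently, first draw such a grid distribution and then her action. This does not change the law of the play, and it changes each threat by at most $\eta$.

The result is a run of the finite decision process. Almost surely, the pairs that occur infinitely often form an end component $E$ [10], which contains $s_n$ for all large $n$. Under the hypothesis of the claim, all pairs of $E$ have threat at most $r$.

For each $j$, take a limit point $\phi^j$ of the empirical distributions along times at which the average reward of player $j$ tends to $f_j$. Then $\phi^j$ is a flow of $E$ with $\mathit{rew}(\phi^j)\ge f$ and $\mathit{rew}_j(\phi^j)=f_j$. So $f\in Z_r(s_n)$ for all large $n$.

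*Claim 3.* By Carathéodory's theorem, each flow can be replaced by one with the same mean reward and at most $|S|+k+1$ pairs in its support. At most $2|S|$ further pairs keep the states of the end component strongly connected. It therefore suffices to enumerate the end components with polynomially many pairs and, for each $i$, the index $j$ that attains the minimum. Each such choice leaves a linear feasibility problem of polynomial size. ∎
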